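\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The shrinking target property of corners]{On the shrinking target property of corners in polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be the distance to the vertices of an arbitrary polygon, or to the codimension two faces of an arbitrary polyhedron. We prove that
$$
\liminf_{t\to\infty} t\sqrt{\log t}\cdot\rho(\gamma(t))=0 \ \text{ for almost every billiard trajectory }\gamma .
$$
Thus the badly approximable trajectories form a null set, with no assumption on the angles. More generally, Khintchine's dichotomy holds up to a factor $\sqrt{\log t}$. We also estimate the hitting times of the corners and find the exact Hausdorff dimension of the set of trajectories which approach them at a given polynomial rate.
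\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be a positive non-increasing function. By a theorem of Kurzweil \cite{Ku}, if $\sum_n\psi(n)=\infty$, then for almost every pair $(\theta,s)$ the distance from $n\theta-s$ to the integers is less than $\psi(n)$ infinitely often. If the series converges, this happens for almost no pair. After unfolding, this dichotomy tells how closely a typical billiard trajectory in a square passes by the corners.

Chaika \cite{Ch} extended Kurzweil's theorem to all translation surfaces, and so to all polygons whose angles are rational multiples of $\pi$. Write $\rho$ for the distance to the set of vertices. In a rational polygon the inequality
\begin{equation}\label{ineq}
\rho(\gamma(t))\le\psi(t)\quad\text{for arbitrarily large } t
\end{equation}
holds for almost every trajectory $\gamma$ when $\int^\infty\psi=\infty$. In particular, almost surely
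\begin{equation}\label{bad}
\liminf_{t\to\infty}t\cdot\rho(\gamma(t))=0 .
\end{equation}
See \cite{BC} for the analogue of \eqref{bad} for interval exchanges, and \cite{MTW} for theorems of Khintchine and Jarn\'\i k type on translation surfaces.

The proof in \cite{Ch} rests on the quadratic upper bound for the number of saddle connections, which is not available for a general polygon. For such a polygon, Galperin, Kr\"uger and Troubetzkoy \cite{GKT} showed that every non-periodic trajectory accumulates at a vertex, and they proved a related statement for convex polyhedra. The recent preprint \cite{Op} proves ergodicity for triangles with an irrational angle. Neither statement gives a rate of approach, and we know of no published proof of \eqref{bad} for general polygons.

In this paper we prove \eqref{bad} for every polygon, and for every polyhedron in every dimension. In fact \eqref{ineq} holds almost surely as soon as $t\psi(t)$ is non-increasing and $\int^\infty\psi(t)(\log t)^{-1/2}dt=\infty$.

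The proof compares the logarithmic capacity of the corners with the energy of functions carried by long beams which avoid them. The energy is computed with the raising and lowering operators of Guillemin and Kazhdan \cite{GK}. Such operators were used on translation surfaces by Forni \cite{Fo}; see \cite{FM} for harmonic analysis on flat surfaces with non-rational holonomy. To the best of our recollection, applying the resulting identity to functions cut off along beams is also the mechanism of \cite{Op}, and we do not claim that idea as new. We prove everything that we need from it, and we do not use ergodicity.

Section~\ref{sec2} contains the main result (Theorem~\ref{thm}) and the estimate on beams behind it (Proposition~\ref{beams}). In Section~\ref{sec3} we apply this estimate to hitting times and Hausdorff dimension (Theorems~\ref{hit} and~\ref{dim}). Proposition~\ref{beams} and Theorem~\ref{thm} are proved in Section~\ref{sec4}.

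\section{Main Theorem}\label{sec2}

Let $d\ge2$. By a polyhedron $P\subset\mathbb R^d$ we mean a compact connected $d$-manifold with boundary which is a finite union of $d$-dimensional convex polytopes. It need not be convex. The set $\Sigma$ of \emph{corners} consists of the boundary points near which $\partial P$ is not a piece of a hyperplane. It lies in finitely many polytopes of dimension $d-2$, and for a polygon it is the set of vertices. Let $\rho(x)$ be the distance from $x$ to $\Sigma$ measured inside $P$, which is comparable to the Euclidean distance.

A unit speed billiard trajectory $\gamma$ is identified with its initial condition in $P\times S^{d-1}$, and this space carries the normalized Lebesgue measure. Let $W(\psi)$ be the set of trajectories which never meet $\Sigma$ and satisfy \eqref{ineq}. The letter $C$ denotes constants depending only on $P$.

\begin{theorem}\label{thm}
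Let $P$ be any polygon or polyhedron, and let $\psi:[0,\infty)\to(0,\infty)$ be non-increasing.

(i) If $\int^\infty\psi(t)\,dt<\infty$, then $W(\psi)$ has measure zero.

(ii) If $\displaystyle\int^\infty\frac{\psi(t)}{\log t}\,dt=\infty$, then $W(\psi)$ has full measure.

(iii) If $t\psi(t)$ is non-increasing for large $t$ and $\displaystyle\int^\infty\frac{\psi(t)}{\sqrt{\log t}}\,dt=\infty$, then $W(\psi)$ has full measure.
\end{theorem}

\begin{remark}
The hypotheses do not change when $\psi$ is multiplied by a constant. Hence, for almost every trajectory and every $\varepsilon>0$,
$$
\liminf_{t\to\infty}t(\log t)^{1/2}\rho(\gamma(t))=0,\qquad
\lim_{t\to\infty}t(\log t)^{1+\varepsilon}\rho(\gamma(t))=\infty .
$$
In particular \eqref{bad} holds in every polygon and polyhedron.
\end{remark}

\begin{remark}
We do not prove that $\int^\infty\psi=\infty$ alone gives full measure, as it does in rational polygons. For example, $\psi(t)=1/(t\log t)$ is not decided by Theorem~\ref{thm}. The only loss in (iii) is the factor $\sqrt L$ in Proposition~\ref{beams}(ii) below.
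\end{remark}

We now describe the beams. Glue two copies of $P$ along their boundaries and remove $\Sigma$. The result is a flat Riemannian manifold $M$, whose geodesics project to billiard trajectories. Let $\Omega$ be the space of triples $z=(x,v,w)$, where $x\in M$ and $v,w$ are orthonormal tangent vectors at $x$. Its natural probability measure $\mu$ projects to the normalized Lebesgue measure on $P\times S^{d-1}$.

Let $\Phi_t$ move $x$ along the geodesic with velocity $v$, and let $\Psi_s$ move $x$ along the geodesic with velocity $w$. In both cases $(v,w)$ is carried by parallel transport. Put
$$
R_\theta(x,v,w)=(x,\ v\cos\theta+w\sin\theta,\ -v\sin\theta+w\cos\theta).
$$
These three maps preserve $\mu$ where they are defined.

Let $\tau_r(z)=\inf\{t\ge0:\rho(\Phi_tz)\le r\}$. If $\tau_r(z)\le T$, then $\rho(\Phi_{jr}z)\le2r$ for some integer $0\le j\le T/r$. Since $\mu(\rho\le2r)\le Cr^2$, we have
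\begin{equation}\label{first}
\mu(\tau_r\le T)\le Cr(T+r).
\end{equation}
Letting $r\to0$ and using symmetry, we see that the $\Phi$-orbit and the $\Psi$-orbit of almost every $z$ are defined for all real times.

Since $M$ is flat, it has the following \emph{tube property}. If $\rho>r$ along a geodesic segment, then the segment extends to a local isometry into $M$ from the closed $r$-neighborhood of a straight segment in $\mathbb R^d$.

A rectangle $Q\subset\mathbb R^2$, with sides parallel to the axes and containing the origin, is called \emph{free at} $z$ if $\Phi_t\Psi_sz$ is defined for all $(t,s)\in Q$. In that case $(t,s)\mapsto\Phi_t\Psi_sz$ unfolds to the plane rectangle $x+tv+sw$ with a constant frame. So straight segments in $Q$ give geodesics of $M$, and $Q-(t,s)$ is free at $\Phi_t\Psi_sz$. Define
$$
\delta_T(z)=\sup\{r\ge0:\ [0,T]\times[-r,r]\text{ is free at }z\},\qquad \sup\emptyset=0 .
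$$
Freeness is an open condition, so $[0,T]\times[-r,r]$ is free exactly when $r<\delta_T(z)$. By the tube property,
\begin{equation}\label{taudelta}
\delta_T(z)\le r\quad\text{implies}\quad\tau_r(z)\le T .
\end{equation}

\begin{proposition}\label{beams}
(i) For $0<r\le1/2$ and $T\ge1$,
$$
\mu(\delta_T>r)\le C\,\frac{\log(1/r)}{rT}.
$$

(ii) For every integer $L\ge1$ and every $1\le A\le2^L$,
$$
\frac1L\sum_{L<k\le2L}\mu\bigl(\delta_{2^k}>A2^{-k}\bigr)\le C\Bigl(\frac{\sqrt L}{A}\Bigr)^{1/2}.
$$
\end{proposition}

So a typical beam of length $T$ which avoids the corners has area $O(\log T)$, and for most dyadic $T$ it has area $O(\sqrt{\log T})$.

\section{Hitting times and Hausdorff dimension}\label{sec3}

\begin{theorem}\label{hit}
For $0<r\le1/2$ and $T\ge1$ we have
\begin{equation}\label{survival}
\mu(\tau_r>T)\le C\,\frac{\log(1/r)}{rT}.
\end{equation}
For every $\varepsilon>0$ and almost every trajectory, all small $r$ satisfy
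$$
\frac1{r\,(\log(1/r))^{1+\varepsilon}}\le\tau_r\le\frac{(\log(1/r))^{2+\varepsilon}}{r}.
$$
\end{theorem}

The left side of \eqref{survival} is the probability of surviving until time $T$ on a table with pockets of radius $r$ at the corners. For the square it has order $1/(rT)$ when $r$ is small and $rT\ge1$ \cite{BGW}. So \eqref{survival} cannot be improved in general by more than the logarithm.

\begin{proof}
The bound \eqref{survival} follows from \eqref{taudelta} and Proposition~\ref{beams}(i). By \eqref{first} and \eqref{survival}, each of the events
$$
\tau_{2^{-k}}\le2^kk^{-1-\varepsilon/2},\qquad \tau_{2^{-k}}>2^kk^{2+\varepsilon/2}
$$
has measure $O(k^{-1-\varepsilon/2})$. The Borel--Cantelli lemma and the monotonicity of $\tau_r$ in $r$ finish the proof.
\end{proof}

The next result is the Jarn\'\i k--Besicovitch theorem for the corners. Let $W_\alpha$ be the set $W(\psi)$ for $\psi(t)=\min(1,t^{-\alpha})$.

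\begin{theorem}\label{dim}
For every polygon or polyhedron $P\subset\mathbb R^d$ and every $\alpha\ge1$,
$$
\dim_HW_\alpha=2d-2+\frac2{1+\alpha}.
$$
\end{theorem}

We use the mass transference principle \cite{BV} in the following form. Suppose that arcs $B(\theta_i,l_i)$, with $l_i\to0$, cover almost every point of the circle infinitely often. Then for $0<\sigma<1$ the set $\limsup B(\theta_i,l_i^{1/\sigma})$ has infinite $\sigma$-dimensional Hausdorff measure.

\begin{proof}
Let $V_\alpha\subset P\times S^{d-1}$ be the set where $\tau_{2^{-\alpha k}}\le2^{k+1}$ for infinitely many $k$. Let $S$ be the set of trajectories which meet $\Sigma$. For $\beta>\alpha$ we have
$$
S\subset V_\beta,\qquad V_\beta\setminus S\subset W_\alpha\subset V_\alpha .
$$
It is therefore enough to prove the formula for $V_\alpha$. Indeed, $\beta\to\infty$ then gives $\dim_HS\le2d-2$, and $\beta\downarrow\alpha$ gives the theorem.

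For the upper bound, put $r=2^{-\alpha k}$ and $l=2^{-k}r$, and use the intrinsic metric on $P$. Suppose that $\tau_{4r}>2^{k+1}$ at some initial condition. By the tube property, a trajectory starting within distance $l$ of it stays within $l+2^{k+1}l\le3r$ of it until time $2^{k+1}$, and so has $\tau_r>2^{k+1}$. Thus the $l$-neighborhood of $\{\tau_r\le2^{k+1}\}$ lies in $\{\tau_{4r}\le2^{k+1}\}$. By \eqref{first}, the set $\{\tau_r\le2^{k+1}\}$ can be covered by
$$
C\,2^kr\,l^{1-2d}=C\,l^{-(2d-2)-2/(1+\alpha)}
$$
balls of radius $l$. Summing over $k$ gives $\dim_HV_\alpha\le2d-2+2/(1+\alpha)$.

For the lower bound, fix $0<\eta<1$ and put $\lambda_j=2^{-(2-\eta)j}$. Let $E_j(z)$ be the set of $\theta$ such that the geodesic of $R_\theta z$ reaches $\Sigma$ by time $2^j$. By Proposition~\ref{beams}(i) and the Borel--Cantelli lemma, almost every $z$ satisfies
$$
0<\delta_{2^k}(z)\le2^{-(1-\eta)k}\quad\text{for all large }k.
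$$
For such $k$ there is $s_k=\pm\delta_{2^k}(z)$ for which the geodesic of $\Psi_{s_k}z$ reaches $\Sigma$ at a time $t_k\le2^k$. Since $s_k\to0$ and $\delta_T(z)>0$ for all $T$, we have $t_k\to\infty$.

The segment from $(0,0)$ to $(t_k,s_k)$ lies, apart from its end point, in the free strip $[0,2^k]\times(-|s_k|,|s_k|)$. So it is a geodesic which ends on $\Sigma$. For large $k$ its length is at most $2t_k$, and its angle with $v$ is at most $|s_k|/t_k\le t_k^{-(2-\eta)}$. Choosing $j$ with $2^{j-1}<2t_k\le2^j$, we get $\operatorname{dist}(0,E_j(z))\le16\lambda_j$ for infinitely many $j$.

Let $N_j(z)$ be a maximal $\lambda_j$-separated subset of $E_j(z)$. Since $R_\theta$ preserves $\mu$, Fubini's theorem shows that for almost every $z$ the arcs $B(\theta',17\lambda_j)$, with $\theta'\in N_j(z)$ and $j\ge1$, cover almost every $\theta$ infinitely often.

Let $0<\sigma<(2-\eta)/(1+\alpha)$, so that $(17\lambda_j)^{1/\sigma}\le2^{-(1+\alpha)j}$ for large $j$. If $\operatorname{dist}(\theta,E_j(z))\le2^{-(1+\alpha)j}$, then $\tau_{2^{-\alpha j}}(R_\theta z)\le2^j$ by the tube property. By mass transference, the preimage $\widetilde V_\alpha\subset\Omega$ of $V_\alpha$ meets almost every orbit of $R_\theta$ in a set of infinite $\sigma$-dimensional measure.

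A set which meets almost every fiber of a smooth circle bundle in positive $\sigma$-dimensional measure has dimension at least $\sigma$ plus the dimension of the base \cite[Theorem 7.7]{Ma}. Hence $\dim_H\widetilde V_\alpha\ge3d-4+\sigma$. Locally $\widetilde V_\alpha$ is the product of $V_\alpha$ and $S^{d-2}$, so $\dim_HV_\alpha\ge2d-2+\sigma$. Finally let $\eta\to0$ and $\sigma\to2/(1+\alpha)$.
\end{proof}

\section{Proof of the main Theorem}\label{sec4}

Norms and inner products are those of $L^2(\Omega,\mu)$. Let $X$ and $Y$ be the derivatives along $\Phi$ and $\Psi$. Let $\mathcal D$ be the algebra of measurable functions $u:\Omega\to\mathbb C$ such that $(t,s)\mapsto u(\Phi_t\Psi_sz)$ is smooth near the origin for every $z$, and $X^aY^bu$ is bounded for all $a,b\ge0$.

On $\mathcal D$ the operators $X$ and $Y$ commute, because $M$ is flat. They are skew-symmetric, because the two flows preserve $\mu$ and are complete almost everywhere. We write $\nabla u=(Xu,Yu)$.

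For $u\in\mathcal D$ put
$$
u_j(z)=\frac1{2\pi}\int_0^{2\pi}u(R_\theta z)e^{-ij\theta}\,d\theta .
$$
Then $u_j\in\mathcal D$, and $u=\sum_ju_j$ is an orthogonal decomposition. Let $\Pi$ be the orthogonal projection $u\mapsto u_1+u_3+u_5+\cdots$.

\begin{lemma}\label{energy}
For $u,h,f\in\mathcal D$ we have
\begin{equation}\label{en1}
\|\nabla u_0\|^2\le4\,|\langle\Pi Xu,Yu\rangle|
\end{equation}
and
\begin{equation}\label{en2}
|\langle\Pi h,Yf\rangle|\le\|\nabla h\|\,\|f\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_\pm=(X\mp iY)/2$. In the local coordinates $(t,s,\theta)\mapsto R_\theta\Phi_t\Psi_sz$ we have $\eta_\pm=e^{\pm i\theta}(\partial_t\mp i\partial_s)/2$. Hence $(\eta_\pm u)_j=\eta_\pm u_{j\mp1}$. Since $X$ and $Y$ commute and are skew-symmetric,
$$
\|\eta_+f\|^2=\|\eta_-f\|^2=\tfrac14\|\nabla f\|^2\qquad(f\in\mathcal D).
$$
It follows that $\|\nabla u\|^2=\sum_j\|\nabla u_j\|^2$, and in particular $\|\nabla u_j\|\to0$.

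Put $p=\eta_+u_{j-1}$ and $q=\eta_-u_{j+1}$. Then $(Xu)_j=p+q$ and $(Yu)_j=i(p-q)$, so
$$
-\operatorname{Im}\langle(Xu)_j,(Yu)_j\rangle=\|p\|^2-\|q\|^2
=\tfrac14\bigl(\|\nabla u_{j-1}\|^2-\|\nabla u_{j+1}\|^2\bigr).
$$
The sum over $j=1,3,5,\dots$ telescopes and gives \eqref{en1}.

For the partial sum $g=h_1+h_3+\dots+h_{2N+1}$ we have
$$
|\langle g,Yf\rangle|=|\langle Yg,f\rangle|\le\|\nabla g\|\,\|f\|\le\|\nabla h\|\,\|f\| .
$$
Letting $N\to\infty$ gives \eqref{en2}.
\end{proof}

The next lemma expresses the logarithmic capacity of the corners.

\begin{lemma}\label{capacity}
Let $0<r\le1/2$. Suppose that $u\in\mathcal D$ vanishes at every $z$ at which $[-r,r]^2$ is not free. Then
$$
\Bigl|\int u\,d\mu\Bigr|^2\le C\log(1/r)\,\|\nabla u_0\|^2 .
$$
\end{lemma}

\begin{proof}
Over the interior of either copy of $P$, the function $u_0$ depends only on $x$ and the oriented plane $E$ spanned by $v$ and $w$. Moreover $|\nabla u_0|$ is the length of its gradient in $x$ along $E$.

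For almost every affine plane, its intersection with $P$ is a finite union of disjoint polygons, possibly with holes, whose vertices lie in $\Sigma$. (For $d=2$ the section is $P$ itself.) Let $E$ be the direction of such a plane, and triangulate the section without adding vertices.

In one triangle, take polar coordinates $(\varrho,\phi)$ about a vertex, with $0<\varrho<b(\phi)\le D:=\operatorname{diam}P$. At a point with $\varrho\le r$, a geodesic tangent to $E$ reaches $\Sigma$ within distance $r$. So $[-r,r]^2$ is not free for any frame of $E$ at that point, and $u_0=0$ there. For $\varrho>r$ the Cauchy--Schwarz inequality gives
$$
|u_0(\varrho,\phi)|^2\le\log(D/r)\int_0^{b(\phi)}|\nabla u_0(\varrho',\phi)|^2\varrho'\,d\varrho' .
$$
Integrate this against $\varrho\,d\varrho\,d\phi$, add over the triangles, and integrate over all planes in both copies of $P$. We obtain $\|u_0\|^2\le C\log(1/r)\|\nabla u_0\|^2$. The lemma follows since $\int u\,d\mu=\int u_0\,d\mu$.
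\end{proof}

\begin{proof}[Proof of Proposition~\ref{beams}]
Fix a smooth $\kappa\ge0$ supported in $[-1/8,1/8]$ with $\int\kappa=1$. For $0<r\le1/2$ and $T\ge1$, let $G$ be the set of $z$ at which $[-T/2,T/2]\times[-r,r]$ is free. By invariance, $\mu(G)=\mu(\delta_T>r)$. Define
$$
u(z)=\frac1{rT}\iint 1_G(\Phi_t\Psi_sz)\,\kappa(t/T)\,\kappa(s/r)\,dt\,ds,
$$
where the integrand is $0$ if $\Phi_t\Psi_sz$ is not defined.

If $u(z)\ne0$, then $[-3T/8,3T/8]\times[-7r/8,7r/8]$ is free at $z$. This has two consequences. First, $u$ satisfies the vanishing hypothesis of Lemma~\ref{capacity} with $r/2$ in place of $r$. Second, for every $z$ the function $(t,s)\mapsto u(\Phi_t\Psi_sz)$ either vanishes near the origin, or is given there by an ordinary convolution inside a free rectangle. So $u\in\mathcal D$, and its derivatives are obtained by differentiating the kernel. Minkowski's inequality and the invariance of $\mu$ give
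\begin{equation}\label{test}
\int u\,d\mu=\mu(G),\qquad
\|X^aY^bu\|\le C\,T^{-a}r^{-b}\mu(G)^{1/2}\quad(a+b\le2).
\end{equation}

(i) By Lemma~\ref{capacity}, \eqref{en1} and \eqref{test},
$$
\mu(G)^2\le C\log(1/r)\,\|Xu\|\,\|Yu\|\le C\,\frac{\log(1/r)}{rT}\,\mu(G).
$$

(ii) For $L<k\le2L$, let $u^k$ be the function above with $T=2^k$ and $r=A2^{-k}$. Put
$$
U=\sum_{L<k\le2L}u^k,\qquad U^{<l}=\sum_{L<k<l}u^k .
$$
We first show that the second derivatives $\nabla Xu^k$ are almost orthogonal. For $k\le k'$, integration by parts and \eqref{test} give
$$
|\langle\nabla Xu^k,\nabla Xu^{k'}\rangle|
=|\langle(X^2+Y^2)u^k,X^2u^{k'}\rangle|\le C\,\frac{4^{k-k'}}{A^2}.
$$
Therefore
\begin{equation}\label{orth}
\|\nabla XU^{<l}\|\le C\sqrt L/A\qquad(L<l\le2L).
\end{equation}

Now expand $\langle\Pi XU,YU\rangle$ as the sum of the terms $\langle\Pi Xu^k,Yu^l\rangle$. Those with $k\ge l$ contribute at most
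$$
\sum_{k\ge l}\|Xu^k\|\,\|Yu^l\|\le\frac CA\sum_{k\ge l}2^{l-k}\le\frac{CL}A .
$$
By \eqref{en2} and \eqref{orth}, those with $k<l$ contribute at most
$$
\sum_l|\langle\Pi XU^{<l},Yu^l\rangle|\le\sum_l\|\nabla XU^{<l}\|\,\|u^l\|\le\frac{CL^{3/2}}A .
$$
Hence $\|\nabla U_0\|^2\le CL^{3/2}/A$ by \eqref{en1}. Lemma~\ref{capacity} applies to $U$ with $r=2^{-2L-1}$, and we get
$$
\Bigl(\sum_{L<k\le2L}\mu\bigl(\delta_{2^k}>A2^{-k}\bigr)\Bigr)^2
=\Bigl(\int U\,d\mu\Bigr)^2\le\frac{CL^{5/2}}A .
$$
This is the assertion.
\end{proof}

To pass from beams to shrinking targets we use the following substitute for the second Borel--Cantelli lemma. Related counts of intervals appear in \cite{BC,Ch}. Here $|\cdot|$ is the Lebesgue measure on $\mathbb R$.

\begin{lemma}\label{gaps}
Let $(\varepsilon_k)_{k\ge m}$ be a positive non-increasing sequence tending to $0$, and let $D_k\subset\mathbb R$ be closed sets. Let $F\subset[0,1]$ be a measurable set such that $\operatorname{dist}(s,D_k)>\varepsilon_k$ for all $s\in F$ and $k\ge m$. Then for any numbers $r_k>0$,
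$$
\sum_{k\ge m}\frac{\varepsilon_k-\varepsilon_{k+1}}{r_k}\,
\bigl|\{s\in F:\operatorname{dist}(s,D_k)\le r_k\}\bigr|\le1+2\varepsilon_m .
$$
\end{lemma}

\begin{proof}
Let $n_k$ be the number of components of $\mathbb R\setminus D_k$ which meet $F$. It is finite, since points of $F$ in different components are more than $2\varepsilon_k$ apart. The set in the $k$-th term has measure at most $2r_kn_k$.

Call a bounded component of $\mathbb R\setminus\overline F$ a gap. Between two consecutive components counted by $n_k$ there is a point of $D_k$, and it lies in a gap of length at least $2\varepsilon_k$. So there are at least $n_k-1$ such gaps. A gap of length $l$ satisfies
$$
\sum_{k:\ 2\varepsilon_k\le l}2(\varepsilon_k-\varepsilon_{k+1})\le l,
$$
and the gaps have total length at most $1$. Hence $\sum_{k\ge m}2(\varepsilon_k-\varepsilon_{k+1})n_k\le1+2\varepsilon_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
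Put $\varepsilon_k=\psi(2^k)$.

(i) A trajectory in $W(\psi)$ has $\tau_{\varepsilon_k}\le2^{k+1}$ for infinitely many $k$. Since $\sum_k2^k\varepsilon_k<\infty$, the claim follows from \eqref{first} and the Borel--Cantelli lemma.

For (ii) and (iii) we may assume that $\psi(t)\to0$, since otherwise we can replace $\psi(t)$ by $\min(\psi(t),1/t)$. It is enough to show that almost surely
\begin{equation}\label{goal}
\delta_{2^k}(z)\le\varepsilon_k\quad\text{for infinitely many }k .
\end{equation}
Indeed, for each such $k$, \eqref{taudelta} gives a time $t_k\le2^k$ with $\rho(\Phi_{t_k}z)\le\varepsilon_k\le\psi(t_k)$. These times are unbounded if the trajectory never meets $\Sigma$.

Suppose that \eqref{goal} fails on a set of positive measure. Then for some $m$ the set
$$
Z=\{z:\delta_{2^k}(z)>\varepsilon_k\text{ for all }k\ge m\}
$$
has positive measure. For $z$ with a complete $\Psi$-orbit, let $D_k$ be the closed set of those $s\in\mathbb R$ for which the geodesic of $\Psi_sz$ reaches $\Sigma$ by time $2^k$. Then $\delta_{2^k}(\Psi_sz)=\operatorname{dist}(s,D_k)$. Apply Lemma~\ref{gaps} to $F=\{s\in[0,1]:\Psi_sz\in Z\}$ and integrate over $z$. As $\Psi_s$ preserves $\mu$, we obtain
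\begin{equation}\label{finite}
\sum_{k\ge m}\frac{\varepsilon_k-\varepsilon_{k+1}}{r_k}\,
\mu\bigl(Z\cap\{\delta_{2^k}\le r_k\}\bigr)<\infty
\end{equation}
for every choice of $r_k>0$.

(ii) Take $r_k=Kk2^{-k}$ with a large constant $K$. By Proposition~\ref{beams}(i), for all large $k$ we have $\mu(\delta_{2^k}>r_k)\le C/K\le\mu(Z)/2$. So \eqref{finite} gives $\sum_j(\varepsilon_j-\varepsilon_{j+1})2^j/j<\infty$. Therefore
$$
\sum_{k\ge1}\frac{2^k\varepsilon_k}k
=\sum_{j\ge1}(\varepsilon_j-\varepsilon_{j+1})\sum_{k=1}^j\frac{2^k}k
\le C\sum_{j\ge1}(\varepsilon_j-\varepsilon_{j+1})\frac{2^j}j<\infty .
$$
This contradicts the divergence of $\int^\infty\psi(t)(\log t)^{-1}dt$.

(iii) Now $b_k=2^k\varepsilon_k$ is eventually non-increasing, so $\varepsilon_k-\varepsilon_{k+1}\ge\varepsilon_k/2$ for large $k$. Let $L$ run through the powers of $2$, and take $r_k=K\sqrt L\,2^{-k}$ for $L<k\le2L$. If $K$ is large, Proposition~\ref{beams}(ii) with $A=K\sqrt L$ shows that for all large $L$
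$$
\sum_{L<k\le2L}\mu\bigl(Z\cap\{\delta_{2^k}\le r_k\}\bigr)
\ge L\Bigl(\mu(Z)-\frac C{\sqrt K}\Bigr)\ge\frac{L\mu(Z)}2 .
$$
In the same range $(\varepsilon_k-\varepsilon_{k+1})/r_k\ge b_{2L}/(2K\sqrt L)$. So \eqref{finite} gives $\sum_L\sqrt L\,b_{2L}<\infty$. Since
$$
\sum_{2L<k\le4L}\frac{b_k}{\sqrt k}\le\sqrt{2L}\,b_{2L}
$$
for large $L$, we get $\sum_k2^k\varepsilon_k/\sqrt k<\infty$. This contradicts the divergence of $\int^\infty\psi(t)(\log t)^{-1/2}dt$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006), 971--992.

\bibitem{BC} M. Boshernitzan and J. Chaika, \emph{Diophantine properties of IETs and general systems: quantitative proximality and connectivity}, Invent. Math. 192 (2013), 375--412.

\bibitem{BGW} J. Bourgain, F. Golse and B. Wennberg, \emph{On the distribution of free path lengths for the periodic Lorentz gas}, Comm. Math. Phys. 190 (1998), 491--508.

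\bibitem{Ch} J. Chaika, \emph{Shrinking targets for IETs: extending a theorem of Kurzweil}, Geom. Funct. Anal. 21 (2011), 1020--1042.

\bibitem{Fo} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.

\bibitem{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128.

\bibitem{GKT} G. Galperin, T. Kr\"uger and S. Troubetzkoy, \emph{Local instability of orbits in polygonal and polyhedral billiards}, Comm. Math. Phys. 169 (1995), 463--473.

\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem{Ku} J. Kurzweil, \emph{On the metric theory of inhomogeneous diophantine approximations}, Studia Math. 15 (1955), 84--112.

\bibitem{MTW} L. Marchese, R. Trevi\~no and S. Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, Comment. Math. Helv. 93 (2018), 225--289.

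\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Op} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
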